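\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Non-minimal Yang-Mills connections on all nearly round four-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth metric on $S^4$ whose conformal class is sufficiently $C^0$-close to the round one admits an irreducible $SU(2)$ Yang-Mills connection which is neither self-dual nor anti-self-dual. The metric need not be symmetric or generic, and no non-degeneracy is assumed of the solutions on the round sphere. As an application, every closed, simply connected four-manifold with sufficiently pinched positive curvature carries a non-minimal Yang-Mills connection.
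\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth Riemannian metric on $S^4\subset\R^5$, and let $E$ be an $SU(2)$-bundle over $S^4$ with second Chern number $k$. With the norm $|\xi|^2=-\operatorname{tr}\xi^2$ on $\mathfrak{su}(2)$, a connection $A$ with curvature $F_A$ has energy
\[ YM_g(A)=\int_{S^4}|F_A|_g^2\,dV_g\ \ge\ 8\pi^2|k|. \]
The critical points of $YM_g$ are the \emph{Yang-Mills connections}. Equality holds for the self-dual and anti-self-dual connections, or \emph{instantons}, and any other critical point is called \emph{non-minimal}. We write $g_0$ for the round metric and $YM=YM_{g_0}$.

On the round sphere, the instantons were classified by Atiyah, Drinfel'd, Hitchin and Manin \cite{ADHM}, and Bourguignon and Lawson \cite{BL} showed that every weakly stable solution is an instanton. The first non-minimal solutions were found by Sibner, Sibner and Uhlenbeck \cite{SSU}, by a min-max argument for circle-invariant connections. Sadun and Segert \cite{SS} and Bor \cite{Bor} obtained others from an action of $SO(3)$. Parker \cite{Pa}, Wang \cite{Wa} and Gritsch \cite{Gr} treated further metrics and four-manifolds with symmetry. More recently, Gursky, Kelleher and Streets \cite{GKS} proved an energy gap for non-minimal solutions on the round sphere, and Waldron and Yin \cite{WY} showed that the critical values below $32\pi^2$ on the trivial bundle form a discrete set.

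To our knowledge, every construction of a non-minimal solution on $S^4$ in the literature uses a continuous group of isometries. Whether such solutions exist for an arbitrary metric is a basic question for the Morse theory proposed by Taubes \cite{T2}, and it has been open even near $g_0$. There are two difficulties in perturbing the round metric.

The first is that the conformal group is not compact, so that solutions may disappear by concentrating at a point. This does happen for some arbitrarily small perturbations of the functional. Indeed, for $\ep\neq0$ the derivative of
\begin{equation}\label{weight}
\int_{S^4}(1+\ep x_5)|F_A|^2\,dV
\end{equation}
along the conformal flow of $\nabla x_5$ is $\pm\ep\int(1-x_5^2)|F_A|^2\,dV$, so every smooth critical point of \eqref{weight} is flat. This is an obstruction of Kazdan-Warner type \cite{KW}. For related identities involving the Weyl tensor, see Gauvrit \cite{Ga}.

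The second difficulty is that the standard perturbation method for non-compact families of solutions, due to Ambrosetti and Badiale \cite{AB} and applied to the Yamabe equation by Ambrosetti and Malchiodi \cite{AM}, requires a non-degenerate critical manifold. We know of no non-minimal solution on the round sphere for which non-degeneracy has been proved.

In this paper we settle the existence problem in a full neighbourhood of the round conformal class. Write $S^4=\C^2\cup\{\infty\}$, and let $H\subset SO(4)$ be generated by the diagonal torus $T^2$ and complex conjugation. We first produce a solution on the round sphere which is a minimum among symmetric connections.

\begin{theorem}\label{thm1}
There are a number $c\in(16\pi^2,32\pi^2)$ and an irreducible Yang-Mills connection of energy $c$ on the trivial bundle over $(S^4,g_0)$, whose gauge class is fixed by $H$ and is a local minimum of $YM$ among the gauge classes fixed by $H$.
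\end{theorem}

A solution with energy in this range is already known from \cite{SSU} (see the discussion in \cite{WY}), and torus-invariant solutions were studied numerically by Radu and Tchrakian \cite{RT}. What we need is the minimizing property. We obtain it from the Yang-Mills $\alpha$-functional of Hong, Tian and Yin \cite{HTY}, the gauge-theoretic version of the Sacks-Uhlenbeck approximation \cite{SU}.

The Hodge star $*_g$ on two-forms depends only on the conformal class of $g$. We measure the distance to the round class by
\[ \delta(g)=\sup_{S^4}\|*_g-*_{g_0}\|, \]
using the operator norm of $g_0$. If $(1+\ep)^{-1}g_0\le e^{2u}g\le(1+\ep)g_0$ for some function $u$ and some $\ep\le1$, then $\delta(g)\le C\ep$. Our main result is the following.

\begin{theorem}\label{thm2}
There are constants $\delta_0,C>0$ with the following property. For every smooth metric $g$ on $S^4$ with $\delta(g)<\delta_0$, the trivial $SU(2)$-bundle carries a smooth, irreducible, non-minimal Yang-Mills connection $A$ for $g$, and
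\[ |YM_g(A)-c|\le C\delta(g). \]
\end{theorem}

No bound on the derivatives of $g$ is required. As a consequence we have:

\begin{theorem}\label{thm3}
There is $\ep>0$ such that every closed, simply connected Riemannian four-manifold with sectional curvatures in $[1-\ep,1]$ carries an irreducible non-minimal $SU(2)$ Yang-Mills connection. The same holds for every smooth hypersurface $\{e^{u(x)}x:x\in S^4\}\subset\R^5$ with $\sup|du|\le\ep$.
\end{theorem}

The constant $\delta_0$ is not explicit, and we do not settle the question for metrics far from the round class.

In the proof of Theorem \ref{thm2}, Smith theory takes the place of non-degeneracy. Since $H$ is the closure of an increasing union of finite $2$-groups, a minimum among $H$-invariant connections forces the whole critical set at level $c$ to have non-zero local cohomology mod $2$. (Smith inequalities play a similar role in Floer theory; see for example Seidel \cite{Se}.) To deal with the conformal group, we use the fact that every blow-up of a metric is flat. Compactness can then be lost only at the level $c$ itself, and a Lusternik-Schnirelmann argument gives a critical point. This is the step that fails for \eqref{weight}.

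Section 2 collects the results we quote and proves Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section 3. The Appendix constructs the gauge-invariant functions used there.

\section{Preliminaries and the symmetric minimizer}

Let $\cA$ be the space of $W^{1,8}$ connections on the trivial $SU(2)$-bundle over $S^4$. These connections are continuous. Let $\cB$ be the space of irreducible elements of $\cA$ modulo $W^{2,8}$ gauge transformations. The group $SO(5)$ acts continuously on $\cA$ and $\cB$. By the slice theorem (see \cite[Section 4.2]{DK}), if $A$ is smooth and irreducible, then $a\mapsto[A+a]$ is a homeomorphism from a small ball in
\[ \mathcal T_A=\{a\in W^{1,8}:D_A^*a=0\} \]
onto a neighbourhood of $[A]$. A reducible Yang-Mills connection on $S^4$ is flat, since $b_2(S^4)=0$. We also use the following results.

\smallskip
(A) (Uhlenbeck \cite{U1}.) A finite-energy Yang-Mills connection on $\R^4$ or $\R^4\setminus\{0\}$ extends to a smooth Yang-Mills connection on a bundle over $(S^4,g_0)$.

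\smallskip
(B) (Gursky, Kelleher and Streets \cite[Theorem 1.1]{GKS}.) An $SU(2)$ Yang-Mills connection on $(S^4,g_0)$ has $F^+\equiv0$ or $\|F^+\|_{L^2}^2\ge8\pi^2$. In the case of equality, $F^+$ is parallel for a Yamabe metric in the conformal class, that is, for a round metric. The same holds for $F^-$.

\smallskip
(C) (The energy identity; Rivi\`ere \cite{Ri}, see also Hong and Schabrun \cite[Section 3]{HS}.) A sequence of Yang-Mills connections of bounded energy on $(S^4,g_0)$ has a subsequence which converges smoothly, up to gauge, away from a finite set. At each point of this set at least one non-flat Yang-Mills bubble on $S^4$ forms. There are finitely many bubbles, and the limit of the energies is the energy of the limit plus the energies of the bubbles. By lower semicontinuity, this identity also holds for $\|F^+\|_{L^2}^2$ and $\|F^-\|_{L^2}^2$ separately.

\smallskip
(D) Let $YM_\alpha(A)=\int(1+|F_A|^2)^\alpha dV$. For a given smooth initial connection and small $\alpha-1>0$, the Yang-Mills $\alpha$-flow has a unique global smooth solution. It decreases $YM_\alpha$, and along a sequence of times it converges smoothly, up to gauge, to a critical point of $YM_\alpha$ \cite[Theorem 1.1, Lemma 2.1]{HTY}. Moreover, there are $\ep_0$ and $C$, independent of $\alpha$ near $1$, such that a smooth critical point with $\int_{B_r}|F|^2<\ep_0$ satisfies $\sup_{B_{r/2}}|F|\le Cr^{-2}\|F\|_{L^2(B_r)}$ \cite[Lemma 3.1]{HS}.

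\subsection{The twist of an invariant connection}

In this section we regard connections as metric connections on the oriented rank three bundle $\operatorname{Ad}E$. Over $S^4$ this does not change the gauge classes. We identify $\C^2\setminus\{0\}$ conformally with the cylinder $\R\times S^3$ by $t=\log|z|$. Let $\sigma(z)=\bar z$, and let $T_j\subset T^2$ be the circle which multiplies $z_j$ by $e^{i\theta}$.

We call a connection on $S^4$, or on the cylinder, \emph{admissible} if it is invariant under a lift of the action of $H$ such that
\begin{itemize}
\item over $\{z_1=0\}$, the circle $T_1$ acts by rotation through $2\theta$ about a unit section $n_1$;
\item over $\{z_2=0\}$, the circle $T_2$ acts by rotation through $\theta$ about a unit section $n_2$.
\end{itemize}
The involution $\sigma$ fixes the quadrant $Q=\{z_1\ge0,\ z_2\ge0\}$ pointwise. It inverts $T^2$, so $\sigma n_j=-n_j$ on the edges of $Q$. Therefore $\sigma$ acts over $Q$ as the rotation through $\pi$ about a unit section $e$. This section is parallel along $Q$ and unique up to sign, and $n_j\perp e$.

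Transport $n_2$ along the quarter circle $Q\cap\{\log|z|=t\}$, and let $\vartheta_A(t)$ be the oriented angle in $e^\perp$ from $n_1$ to the result. We choose $\vartheta_A$ to be continuous and real-valued. It is unique up to sign and multiples of $2\pi$.

If $A$ is defined on $S^4$, then $T^2$ rotates the fibre over each of the poles $0,\infty$ about a single axis. So $n_1=\pm n_2$ at the poles, and $\vartheta_A(\pm\infty)\in\pi\Z$. We define the \emph{twist} of $A$ to be the integer
\[ \tau(A)=\pi^{-1}|\vartheta_A(+\infty)-\vartheta_A(-\infty)|. \]
The invariant connections form an affine space, so $\tau$ depends only on the bundle with its $H$-action. The weights of $T^2$ on the fibres over the poles are $2u_1+\cos\vartheta_A(\pm\infty)\,u_2$, and the tangent spaces there have equivariant Euler classes $u_1u_2$ and $-u_1u_2$. The localization formula for $p_1(\operatorname{Ad}E)=-4k$ gives
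\begin{equation}\label{chern}
k=0\ \text{ if $\tau$ is even},\qquad |k|=2\ \text{ if $\tau$ is odd}.
\end{equation}

\begin{lemma}\label{closed}
Suppose that admissible connections $A_i$, on $S^4$ or on the cylinder, converge in $C^1_{loc}$ up to gauge to a smooth connection $A$. Then $A$ is admissible. Along a subsequence, and with suitable signs and branches, $\vartheta_{A_i}\to\vartheta_A$ locally uniformly, and uniformly in the case of $S^4$. If $A$ is flat, then $\vartheta_A\in\pi\Z$.
\end{lemma}

\begin{proof}
Let $X_j$ be the vector field generating $T_j$. Its lift acts on sections as $\nabla_{X_j}+\Psi_j$, where $\Psi_j$ is a skew endomorphism. Invariance of the connection and commutativity of $T^2$ give
\[ \nabla\Psi_j=\pm X_j\rfloor F,\qquad[\Psi_1,\Psi_2]=\pm F(X_1,X_2). \]
On the fixed set of $T_j$, the field $\Psi_j$ is a prescribed non-zero multiple of the cross product with $n_j$. So the fields $\Psi_j$ of the $A_i$ are locally bounded in $C^1$. The lifts of $\sigma$ are parallel isometries, so they are locally bounded in $C^1$ too. By the Arzel\`a-Ascoli theorem the actions subconverge. The limits satisfy the same first order equations, and so define a smooth action preserving $A$. The convergence of the angles follows. If $A$ is flat, then $\Psi_1$ and $\Psi_2$ are parallel and commute, so they are proportional.
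\end{proof}

Let $\cC$ be the set of smooth admissible connections on $S^4$ with even, non-zero twist. By \eqref{chern} they live on the trivial bundle. Put
\[ c=\inf_{\cC}YM. \]
The next lemma is an instance of the attraction between instantons and anti-instantons exploited in \cite{T1} and \cite{SSU}.

\begin{lemma}\label{strict}
The set $\cC$ is not empty, and $c<32\pi^2$.
\end{lemma}

\begin{proof}
We start from one of Witten's instantons \cite{Wi}. The complement in $S^4$ of the circle $\{|z_1|=1,\ z_2=0\}$ is conformal to $\mathbb D\times S^2$, where $\mathbb D$ is the unit disc with curvature $-1$. Here $T_1$ rotates $\mathbb D$, the circle $T_2$ rotates $S^2$, and $\sigma(w,n)=(\bar w,\kappa n)$ for a reflection $\kappa$. The poles lie on $\{0\}\times S^2$. Put
\[ e^u=\frac{3}{1+|w|^2+|w|^4},\qquad\varphi=w^2e^u,\qquad b=i(\bar\partial u-\partial u). \]
On the bundle $\R^3=TS^2\oplus\R n$, with $TS^2$ regarded as a complex line bundle, define a connection $B$ by
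\[ \nabla n=\varphi\,dn,\qquad\nabla v=\nabla^{S^2}v+ib\,v-\la v,\varphi\,dn\ra n\quad(v\in TS^2). \]
Its self-duality equations are $(d\varphi+ib\varphi)^{0,1}=0$ and $\Delta_{\mathbb D}u=|\varphi|^2-1$, and both hold. The connection extends smoothly over $S^4$ \cite{Wi}.

Let $T_1$ act on $TS^2$ by $e^{2i\theta}$, let $T_2$ act on $\R^3$ by rotations, and let $\sigma$ act by $-\kappa$. These lifts preserve $B$, so they extend over the circle, and they make $B$ admissible. Since $\varphi(0)=0$, the restriction of $B$ to $\{0\}\times S^2$ has the curvature of $TS^2$. In particular $F_B\ne0$ at the pole $z=0$. As $B$ is a non-flat instanton, \eqref{chern} shows that $\tau(B)$ is odd and $YM(B)=16\pi^2$.

Near $z=0$ we use the Euclidean metric and the radial gauge, in which $H$ acts through its representation on the fibre over $0$. The weights of $T^2$ on $\Lambda^2\R^4$ are $0$ and $\pm u_1\pm u_2$, and none of these is $2u_1\pm u_2$. So $F_B(0)$ takes values in the infinitesimal rotations about $n_1(0)$. Write $B=B_1+O(|z|^2)$, where $B_1=\frac12z\rfloor F_B(0)$, and set
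\[ B^\ep=B_1+\chi(|z|/\ep)(B-B_1), \]
with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. This is an invariant connection on the same bundle, and its angle $\vartheta$ is constant for $|z|\le\ep$. Both $F_{B^\ep}$ and $F_B$ equal $F_B(0)+O(\ep)$ on $\{|z|\le3\ep\}$. Hence, for small $\ep$,
\[ \int_{|z|\ge\ep}|F_{B^\ep}|^2=16\pi^2-\frac{\pi^2}2\ep^4|F_B(0)|^2+O(\ep^5)<16\pi^2. \]

Keep $B^\ep$ on $\{|z|\ge\ep\}$. On $\{|z|\le\ep\}$ put its pull-back under the inversion $z\mapsto\ep^2z/|z|^2$, which is conformal and commutes with $H$. Glue the two bundles along $\{|z|=\ep\}$ by the rotation through $\pi$ about $n_1(0)$. This rotation commutes with the action of $H$ and preserves $B_1$, and $B_1$ has no radial component. We obtain a Lipschitz admissible connection with energy less than $32\pi^2$.

The inversion reverses $t$. The gluing map fixes $n_1$ and $n_2$ and reverses $e$, so it reverses the sign of $\vartheta$. The increments of $\vartheta$ over the two halves are therefore equal, and the twist is $2\tau(B)\neq0$. Smoothing and averaging over $H$ completes the proof.
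\end{proof}

\subsection{Existence of the minimizer}

\begin{proof}[Proof of Theorem \ref{thm1}]
We show that $c$ is attained in $\cC$. There are four steps.

\medskip\noindent{\bf Step 1.} A minimizing sequence of $\alpha$-connections.

Take $A_i'\in\cC$ with $YM(A_i')\to c$, and choose $\alpha_i\to1$ such that (D) applies and
\[ YM_{\alpha_i}(A_i')\le|S^4|+YM(A_i')+1/i. \]
By uniqueness, the $\alpha_i$-flow starting at $A_i'$ stays invariant. Its limit $A_i$ is a smooth critical point of $YM_{\alpha_i}$, and $A_i\in\cC$ by Lemma \ref{closed}. Since $|S^4|+YM\le YM_\alpha$, we have $YM(A_i)\to c$.

\medskip\noindent{\bf Step 2.} Compactness on the cylinder.

Every $T^2$-orbit in $S^3$ contains a great circle. So a small ball of radius $r$ in the cylinder has at least $1/r$ disjoint images under $T^2$, and $A_i$ has energy at most $Cr$ on it. By the scale-invariant estimate in (D), $|F_{A_i}|$ is uniformly bounded in the cylindrical metric. In this metric the Euler-Lagrange equation is
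\[ D_{A_i}\big((1+\cosh^4t\,|F_{A_i}|^2)^{\alpha_i-1}*F_{A_i}\big)=0, \]
which gives
\[ |D_{A_i}^*F_{A_i}|\le C(\alpha_i-1)\big(|\nabla_{A_i}F_{A_i}|+|F_{A_i}|\big). \]
In local Coulomb gauges \cite{U2}, the second derivatives on the right can be absorbed in the elliptic $L^8$ estimate. We obtain uniform local $W^{2,8}$ bounds.

Thus every sequence of translates of the $A_i$ subconverges in $C^1_{loc}$, up to gauge, to a smooth Yang-Mills connection of energy at most $c$. The limit is admissible by Lemma \ref{closed}, and it extends to $S^4$ by (A). The action extends too, by the first order equations in the proof of that lemma. By \eqref{chern} and (B), a limit which is not flat has energy at least $16\pi^2$.

\medskip\noindent{\bf Step 3.} The twist is preserved.

Let $I_i=\{t:\vartheta_{A_i}(t)\in\frac\pi2+\pi\Z\}$. This set is not empty, since $\tau(A_i)\ne0$. By Lemma \ref{closed}, a limit of translates centred at points of $I_i$ is not flat. If the diameters of the $I_i$ were unbounded, two such limits would give $c\ge32\pi^2$, contradicting Lemma \ref{strict}. After translating, we may therefore assume that $0\in I_i\subset[-L,L]$, and that $A_i\to A_*$ and $\vartheta_{A_i}\to\vartheta_{A_*}$ locally.

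Fix $t>L$ with $|\vartheta_{A_*}(\pm t)-\vartheta_{A_*}(\pm\infty)|<\pi/4$. Outside $[-L,L]$ the function $\vartheta_{A_i}$ avoids $\frac\pi2+\pi\Z$. It follows that $\vartheta_{A_i}(\pm\infty)=\vartheta_{A_*}(\pm\infty)$ for large $i$. Hence $A_*\in\cC$ and $YM(A_*)=c$.

\medskip\noindent{\bf Step 4.} Properties of the minimizer.

The connection $A_*$ is not flat, so it is irreducible. Since $k=0$, (B) gives $\|F^\pm\|_{L^2}^2=c/2\ge8\pi^2$. Suppose that equality holds. Then $F^+$ is a non-zero parallel section of $\Lambda^+\otimes\operatorname{Ad}E$ for a round metric. The anti-self-dual part of the curvature of this bundle is $\operatorname{ad}F^-$, so the components of $F^-$ commute with those of $F^+$. At a point where $F^-\ne0$, the components of $F^+$ then commute with each other, and the Weitzenb\"ock formula gives $F^+=0$ there. This is a contradiction, so $c>16\pi^2$. (This also follows from \cite{WY}.)

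Finally, let $A$ be any irreducible element of $\cC$. The lifted action of $H$ preserves $\mathcal T_A$ and the $W^{1,8}$ norm defined by $\nabla_A$. If $a\in\mathcal T_A$ is small and $[A+a]$ is fixed by $H$, the slice theorem shows that $a$ is invariant. Thus $A+a$ is a $W^{1,8}$-limit of smooth invariant connections on the same $H$-bundle, and
\begin{equation}\label{locmin}
YM(A+a)\ge c,\qquad A+a\in\cC\ \text{ if $a$ is smooth}.
\end{equation}
Taking $A=A_*$ proves the theorem.
\end{proof}

\section{Existence for nearly round metrics}

For $A\in\cA$, define
\[ m(A)=\int_{S^4}x\,|F_A|^2\,dV\in\R^5, \]
and let
\[ K=\{[A]\in\cB: A\text{ is Yang-Mills for }g_0,\ YM(A)=c,\ m(A)=0\}. \]
This set is $SO(5)$-invariant. By Hersch's lemma \cite{He}, every non-flat connection has a M\"obius transform with $m=0$. If the connection is $H$-invariant, then $m$ lies on the axis through the poles, and a dilation of $\C^2$ suffices. Dilations commute with $H$. So the set $K_*\subset K$ of classes represented by elements of $\cC$ is not empty.

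\begin{lemma}\label{compact}
Let $A_i$ be Yang-Mills connections on the trivial bundle over $(S^4,g_0)$ with $m(A_i)=0$ and $YM(A_i)\to c$. Then a subsequence converges smoothly, up to gauge, to an element of $K$. In particular, $K$ and $K_*$ are compact.
\end{lemma}

\begin{proof}
Apply (C), and refer to the limit and the bubbles as components. We have $\|F_{A_i}^\pm\|_{L^2}^2\to c/2<16\pi^2$. By (B), exactly one component has $F^+\not\equiv0$ and exactly one has $F^-\not\equiv0$. If these components were different, they would be instantons of energy $c/2$. This is impossible, since $8\pi^2<c/2<16\pi^2$. So there is only one non-flat component. If it were a bubble, then $|F_{A_i}|^2dV$ would converge to a point mass, contradicting $m(A_i)=0$. Hence there are no bubbles and the convergence is smooth. The set $K_*$ is closed by Lemma \ref{closed}.
\end{proof}

\subsection{Finite-dimensional reduction}

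We do not know that $K$ is a manifold, so we use gauge-invariant functions in place of coordinates. The following lemma is proved in the Appendix.

\begin{lemma}\label{wilson}
There are a finite-dimensional orthogonal representation $W$ of $SO(5)$ and a gauge-invariant, $SO(5)$-equivariant, real-analytic map $\Phi:\cA\to W$ such that:
\begin{enumerate}
\item[(i)] $|d\Phi_A(a)|\le C\|a\|_{L^1}$, and $A\mapsto d\Phi_A$ is analytic as a map into $L^\infty$;
\item[(ii)] $d^2YM_A(a,a)+2|d\Phi_A(a)|^2>0$ whenever $[A]\in K$ and $0\ne a\in\mathcal T_A$;
\item[(iii)] $\Phi$ is injective on $K$.
\end{enumerate}
\end{lemma}

For a bounded measurable symmetric endomorphism $S$ of $\Lambda^2T^*S^4$ and a vector $y\in W$, set
\[ G_{S,y}(A)=\int_{S^4}\la SF_A,F_A\ra\,dV+|m(A)|^2+|\Phi(A)-y|^2. \]
If $S=S_g:=*_{g_0}*_g$, then the first term is $YM_g(A)$, and $\|S_g-I\|_{L^\infty}=\delta(g)$. The first variation is
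\begin{equation}\label{EL}
\tfrac12dG_{S,y}(A)(b)=\int_{S^4}\big\la(S+2\la m(A),x\ra)F_A,D_Ab\big\ra\,dV+\la\Phi(A)-y,d\Phi_A(b)\ra.
\end{equation}

\begin{lemma}\label{reduction}
There are $\delta_1>0$, an $SO(5)$-invariant open neighbourhood $U$ of $\Phi(K)$, and critical points $A(S,y)\in\cB$ of $G_{S,y}$, depending analytically on $(S,y)$ for $\|S-I\|_{L^\infty}<\delta_1$ and $y\in U$, such that:
\begin{enumerate}
\item[(a)] $A(I,\cdot)$ is equivariant, and $A(I,\Phi(A))=[A]$ for every $g_0$-Yang-Mills connection $A$ with $m(A)=0$ whose class is sufficiently close to $K$;
\item[(b)] if $(S_i,y_i)$ and $(S,y)$ lie in this domain, $S_i\to S$ almost everywhere and $y_i\to y$, then $A(S_i,y_i)\to A(S,y)$;
\item[(c)] the analytic functions $f_S(y)=G_{S,y}(A(S,y))$ satisfy
\[ \nabla f_S(y)=2\big(y-\Phi(A(S,y))\big),\qquad\|f_S-f_I\|_{C^1(U)}\le C\|S-I\|_{L^\infty}. \]
\end{enumerate}
\end{lemma}

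\begin{proof}
Fix a smooth $A_0$ with $[A_0]\in K$. Let $\mathcal T'$ be the dual of the space $\{b\in W^{1,8/7}:D_{A_0}^*b=0\}$. By \eqref{EL} and Lemma \ref{wilson}(i),
\[ \Lambda(S,y,a)=dG_{S,y}(A_0+a),\qquad a\in\mathcal T_{A_0}, \]
is an analytic map into $\mathcal T'$. It vanishes at $(I,\Phi(A_0),0)$. Its derivative in $a$ at this point is $2D_{A_0}^*D_{A_0}$ plus a compact operator, and is Fredholm of index zero by elliptic $L^p$ theory. The associated quadratic form is $d^2YM+2|dm|^2+2|d\Phi|^2$, which is positive by Lemma \ref{wilson}(ii). So the derivative is an isomorphism.

The implicit function theorem gives a locally unique analytic solution $a(S,y)$ of $\Lambda=0$. Near $(I,\Phi(A_0),0)$ we also have
\begin{equation}\label{inverse}
\|a-a'\|_{W^{1,8}}\le C\|\Lambda(S,y,a)-\Lambda(S,y,a')\|_{\mathcal T'}.
\end{equation}
The slice is transverse to the gauge orbits, so $A_0+a(S,y)$ is a critical point of $G_{S,y}$ on all of $\cA$.

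Now consider the set of triples $(S,y,[A])$ with $dG_{S,y}(A)=0$. We have shown that its projection to $(S,y)$ is a local homeomorphism near the compact set $\{(I,\Phi(A),[A]):[A]\in K\}$. By Lemma \ref{wilson}(iii) the projection is injective on this compact set. Hence it is injective on a neighbourhood, which we may take to be of the form
\[ \|S-I\|_{L^\infty}<r,\qquad|\Phi(A)-y|<r,\qquad[A]\in\mathcal U, \]
with $\mathcal U$ invariant. Its inverse defines $A(S,y)$, and (a) follows from uniqueness. We take $U$ and $\delta_1$ so small that finitely many of the local solutions, each defined for all $\|S-I\|_{L^\infty}<\delta_1$, cover the domain.

Applying \eqref{inverse} at $(S_i,y_i)$ to $a(S_i,y_i)$ and $a(S,y)$, we get
\[ \|a(S_i,y_i)-a(S,y)\|_{W^{1,8}}\le C\|(S_i-S)F_{A(S,y)}\|_{L^8}+C|y_i-y|. \]
Dominated convergence gives (b). The formula for $\nabla f_S$ holds because $A(S,y)$ is critical, and the last estimate then gives the bound in (c).
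\end{proof}

On $\Phi(K)$ we have $f_I=c$ and $\nabla f_I=0$. By the \L ojasiewicz gradient inequality, we may shrink $U$ so that
\begin{equation}\label{loj}
|f_I-c|\le C|\nabla f_I|\quad\text{on }U.
\end{equation}
In particular, $c$ is the only critical value of $f_I$. Together with Hersch's lemma, Lemma \ref{compact} and Lemma \ref{reduction}(a), this gives an $\eta_0>0$ such that
\begin{equation}\label{isolated}
c\text{ is the only critical value of $YM$ on $\cA$ in }[c-\eta_0,c+\eta_0].
\end{equation}
This is also a case of the discreteness theorem of Waldron and Yin \cite{WY}.

Since $K$ is compact, we may shrink $U$ and $\delta_1$ further so that every $A=A(S,y)$ satisfies
\begin{equation}\label{bounds}
S+2\la m(A),x\ra\ge\tfrac12,\qquad YM(A)\le C,\qquad\int_{S^4}(1-\la v,x\ra^2)|F_A|^2dV\ge C^{-1}
\end{equation}
for all unit vectors $v\in\R^5$.

\subsection{The conformal parameters}

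Let $\Gamma$ be the group of M\"obius transformations $z\mapsto\lambda z+z_0$, with $\lambda>0$ and $z_0\in\C^2$. The left-invariant metric $\lambda^{-2}(d\lambda^2+|dz_0|^2)$ makes $\Gamma$ a copy of hyperbolic five-space. Fix a smooth metric $g$ with $\delta(g)<\delta_1$. Since $\delta(\gamma^*g)=\delta(g)$ for all $\gamma\in\Gamma$, we can define a smooth function
\[ \cE:\Gamma\times U\to\R,\qquad\cE(\gamma,y)=f_{S_{\gamma^*g}}(y). \]

\begin{lemma}\label{KW}
Let $A=A(S_{\gamma^*g},y)$. Then
\[ |m(A)|+|\Phi(A)-y|\le C|\nabla\cE(\gamma,y)|. \]
If $(\gamma,y)$ is a critical point of $\cE$, then $(\gamma^{-1})^*A$ is, up to gauge, a smooth irreducible Yang-Mills connection for $g$ with energy $\cE(\gamma,y)$.
\end{lemma}

\begin{proof}
The bound for $\Phi(A)-y$ follows from Lemma \ref{reduction}(c). Put $g'=\gamma^*g$ and $\tilde S=S_{g'}+2\la m(A),x\ra$. Write $A=A_0+a$, with $A_0$ smooth and $a\in\mathcal T_{A_0}$. By \eqref{EL} and Lemma \ref{wilson}(i),
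\[ D_{A_0}^*(\tilde SD_{A_0}a)+D_{A_0}D_{A_0}^*a\in L^8. \]
This operator has smooth coefficients and is strongly elliptic by \eqref{bounds}. So $A\in W^{2,8}$.

Assume that $m=m(A)\ne0$, and let $v=m/|m|$. The Lie algebra of $\Gamma$ is complementary to $\mathfrak{so}(5)$ in the algebra of conformal vector fields. It therefore contains a field
\[ X(x)=v-\la v,x\ra x+Rx,\qquad R\in\mathfrak{so}(5),\quad|R|\le C. \]
Let $\phi_s$ be its flow and $A_s=\phi_{-s}^*A$. This curve is differentiable in $\cA$, and its derivative at $s=0$ is $-X\rfloor F_A$ plus an infinitesimal gauge transformation. Since $A$ is critical for $G_{S_{g'},y}$, at $s=0$ we have
\begin{align*}
\frac d{ds}\cE(\gamma\phi_s,y)&=\frac d{ds}YM_{\phi_s^*g'}(A)=\frac d{ds}YM_{g'}(A_s)\\
&=-\frac d{ds}|m(A_s)|^2+2\la\Phi(A)-y,d\Phi_A(X\rfloor F_A)\ra.
\end{align*}
The left side is bounded by $C|\nabla\cE|$, and so is the last term, by Lemma \ref{wilson}(i) and \eqref{bounds}. By conformal invariance, $m(A_s)=\int\phi_s(x)|F_A|^2dV$. As $\la m,Rm\ra=0$, we obtain
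\[ \frac d{ds}|m(A_s)|^2=2|m|\int_{S^4}(1-\la v,x\ra^2)|F_A|^2dV\ge C^{-1}|m|. \]
This proves the estimate. At a critical point of $\cE$ we have $m(A)=0$ and $\Phi(A)=y$. Then \eqref{EL} reduces to the Yang-Mills equation for $g'$, and $a$ is smooth by elliptic regularity.
\end{proof}

For $g=g_0$ we have $\cE(\gamma,y)=f_I(y)$. Lemma \ref{KW} and \eqref{loj} then show that the critical set of $f_I$ is exactly $\Phi(K)$.

The next lemma is where we use that the perturbation comes from a metric.

\begin{lemma}\label{PS}
Suppose that $\gamma_i\to\infty$ in $\Gamma$, that $y_i\to y\in U$, and that
\[ |\nabla\cE(\gamma_i,y_i)|\to0,\qquad\cE(\gamma_i,y_i)\to c'\in[c-\eta_0,c+\eta_0]. \]
Then $c'=c$.
\end{lemma}

\begin{proof}
Write $\gamma_i=R_i\circ d_{\lambda_i}\circ R_i'$, where $R_i,R_i'\in SO(5)$, $d_\lambda(z)=\lambda z$ and $\lambda_i\to0$. Passing to a subsequence, let $R_i\to R$ and $R_i'\to R'$. The metrics $\lambda_i^{-2}d_{\lambda_i}^*R_i^*g$ converge locally uniformly on $\C^2$ to the constant metric $(R^*g)(0)$. Hence $\lambda_i^{-2}\gamma_i^*g$ converges, away from one point $q$, to a metric $g_\infty$ such that $(S^4\setminus\{q\},g_\infty)$ is isometric to Euclidean $\R^4$. In particular $S_{\gamma_i^*g}\to S_{g_\infty}$ almost everywhere, and $\|S_{g_\infty}-I\|_{L^\infty}\le\delta(g)$.

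By Lemma \ref{reduction}(b), $A(S_{\gamma_i^*g},y_i)$ converges in $\cB$ to $A_\infty=A(S_{g_\infty},y)$. By Lemma \ref{KW}, $m(A_\infty)=0$ and $\Phi(A_\infty)=y$. So \eqref{EL} shows that $A_\infty$ is a Yang-Mills connection for $g_\infty$, and its energy is $c'$ by dominated convergence. By elliptic regularity and (A), it gives a smooth Yang-Mills connection of energy $c'$ on the round sphere. The integral $\int\operatorname{tr}F_{A_\infty}\wedge F_{A_\infty}$ vanishes because $A_\infty\in\cA$, so the resulting bundle is trivial. Now \eqref{isolated} gives $c'=c$.
\end{proof}

\subsection{Local cohomology of the critical set}

It is convenient to work on a closed manifold. Choose a compact $H$-invariant domain $N\subset U$ with smooth boundary which contains $\Phi(K)$ in its interior. Let $Z$ be the double of $N$, and extend $f_I|_N$ to a smooth $H$-invariant function $h_0$ on $Z$. Let $\beta$ be a smooth invariant function which vanishes on an invariant open neighbourhood $N_1\subset N$ of $\Phi(K)$ and equals $1$ outside $N$.

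For small $s$, the function $h=h_0+s\beta$ has no critical points in $N\setminus\Phi(K)$. By Sard's theorem we may choose $s$ so that $c-s$ is a regular value of $h_0$. Then $h=f_I$ on $N_1$, and for all small $\eta\in(0,\eta_0/2)$,
\begin{equation}\label{window}
\text{the set of critical points of $h$ in }\{|h-c|\le2\eta\}\text{ is }\Phi(K).
\end{equation}
Write $Z_t=\{h\le c+t\}$. From now on, cohomology has coefficients in $\Z/2$.

\begin{lemma}\label{smith}
For all small $\eta>0$, we have $H^*(Z_\eta,Z_{-\eta})\ne0$.
\end{lemma}

\begin{proof}
Let $Z^H$ be the fixed set of $H$. It is a closed submanifold containing $\Phi(K_*)$. If $y\in Z^H$ is near $\Phi(K_*)$, then $A(I,y)$ is fixed by $H$ and is near $K_*$. By \eqref{locmin},
\[ h(y)\ge YM(A(I,y))\ge c. \]
If $h(y)=c$, then $y$ is a local minimum of $h|_{Z^H}$, and hence a critical point of the invariant function $h$. In that case $A(I,y)\in K$, so its representative in the slice is smooth, and $A(I,y)\in K_*$ by \eqref{locmin}.

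Thus $h>c$ at all points of $Z^H\setminus\Phi(K_*)$ near the non-empty compact set $\Phi(K_*)$. Choose a small compact neighbourhood of $\Phi(K_*)$ in $Z^H$, and take $\eta$ so small that $h>c+\eta$ on its boundary. Its intersection with $Z_\eta$ is open and closed in $Z_\eta^H$, and does not meet $Z_{-\eta}$. So $H^0(Z_\eta^H,Z_{-\eta}^H)\ne0$.

Let $H_n\subset H$ be generated by $\sigma$ and the elements of $T^2$ of order dividing $2^n$. These finite $2$-groups have dense union in $H$. Their fixed sets form a decreasing sequence of closed submanifolds of $Z$, so $Z^{H_n}=Z^H$ for large $n$. For a smooth action of a finite $2$-group on a pair of compact manifolds, the Smith inequality \cite[Chapter III]{Br} bounds the total mod $2$ Betti number of the fixed pair by that of the pair. Therefore
\[ \dim H^*(Z_\eta,Z_{-\eta})\ge\dim H^*(Z_\eta^H,Z_{-\eta}^H)>0.\qedhere \]
\end{proof}

We can now prove the main theorem.

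\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\eta$ as above. Fix a metric on $Z$ which is Euclidean on $N$, and a cut-off function $\chi$ supported in $N_1$ and equal to $1$ on an open neighbourhood $N_2$ of $\Phi(K)$. None of these choices depends on $g$. On the complete manifold $M=\Gamma\times Z$ define
\[ \tilde\cE(\gamma,y)=h(y)+\chi(y)\big(\cE(\gamma,y)-f_I(y)\big). \]
By Lemma \ref{reduction}(c), $\|\tilde\cE(\gamma,\cdot)-h\|_{C^1}\le C\delta(g)$ for every $\gamma$. Put
\[ \Omega=\{|\tilde\cE-c|\le3\eta/2\}. \]
By \eqref{window}, we can choose $\delta_0\le\delta_1$ such that, whenever $\delta(g)<\delta_0$, we have $|\tilde\cE-h|<\eta/4$ on $M$, and $|\nabla\tilde\cE|$ has a positive lower bound on $\Omega\setminus(\Gamma\times N_2)$.

It is enough to find a critical point $(\gamma,y)$ of $\tilde\cE$ in $\Omega$. Such a point lies in $\Gamma\times N_2$, where $\tilde\cE=\cE$. Lemma \ref{KW} then gives an irreducible Yang-Mills connection for $g$. It is non-minimal, because an instanton on the trivial bundle is flat. Also $|\nabla f_I(y)|\le C\delta(g)$, so \eqref{loj} and Lemma \ref{reduction}(c) give $|\cE(\gamma,y)-c|\le C\delta(g)$.

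Suppose that $\tilde\cE$ has no critical point in $\Omega$. We derive a contradiction in three steps.

\medskip\noindent{\bf Step 1.} A deformation.

By Lemma \ref{PS}, for every $\ep>0$,
\begin{equation}\label{grad}
\inf\{|\nabla\tilde\cE(p)|:p\in\Omega,\ |\tilde\cE(p)-c|\ge\ep\}>0.
\end{equation}
By compactness, there is $\mu\in(0,1]$ such that $|\nabla\tilde\cE|\ge\mu$ at all $(\gamma,y)\in\Omega$ with $\operatorname{dist}(\gamma,1)\le1$. Set
\[ \ep=\min\{\mu^2/8,\eta/4\},\qquad M^t=\{\tilde\cE<c+t\},\qquad X=M^{3\eta/2}, \]
and let $O=\{(\gamma,y)\in X:\gamma\ne1\}$.

Let $\psi_t$ be the flow of $-\nabla\tilde\cE/(1+|\nabla\tilde\cE|^2)^{1/2}$. It exists for all time, has speed less than $1$, and does not increase $\tilde\cE$. By \eqref{grad}, there is $T>1$ with $\psi_{T-1}(X)\subset M^\ep$. We claim that
\begin{equation}\label{push}
\psi_T(X)\subset M^{-\ep}\cup O.
\end{equation}
Otherwise some trajectory ends over $\gamma=1$ at a level at least $c-\ep$. During the time interval $[T-1,T]$ it stays in $\Omega$ and within distance $1$ of this fibre. So $\tilde\cE$ drops by at least $\mu^2/2\ge4\ep$, starting below $c+\ep$. This is impossible.

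\medskip\noindent{\bf Step 2.} Two cohomology classes.

Since $|\tilde\cE-h|<\eta/4$, there are inclusions of pairs
\[ \Gamma\times(Z_\eta,Z_{-\eta})\subset(X,M^{-\eta/2})\subset\Gamma\times(Z_{2\eta},Z_{-\eta/4}). \]
Their composite is a homotopy equivalence by \eqref{window}. By Lemma \ref{smith}, there is $0\ne u_0\in H^j(Z_\eta,Z_{-\eta})$ for some $j$. So $1\times u_0$ is the restriction of a class in $H^j(X,M^{-\eta/2})$. By \eqref{grad}, the flow carries $M^{-\ep}$ into $M^{-\eta/2}$ in finite time, so the inclusion $M^{-\eta/2}\subset M^{-\ep}$ is a homotopy equivalence. Hence $1\times u_0$ is the restriction of a class
\[ u\in H^j(X,M^{-\ep}). \]
Let $\omega\in H^5(X,O)$ be the pull-back of the generator of $H^5(\Gamma,\Gamma\setminus\{1\})$. The sets $M^{-\ep}$ and $O$ are open, so we can form
\[ \omega\smile u\in H^{j+5}(X,M^{-\ep}\cup O). \]

\medskip\noindent{\bf Step 3.} The contradiction.

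Let $D\subset\Gamma$ be the closed ball of radius $T+1$ about $1$, and consider the inclusion
\[ \iota:\big(D\times Z_\eta,\ (D\times Z_{-\eta})\cup(\partial D\times Z_\eta)\big)\longrightarrow(X,M^{-\ep}\cup O). \]
The class $\iota^*(\omega\smile u)$ is the cross product of the generator of $H^5(D,\partial D)$ with $u_0$. It is non-zero by the K\"unneth formula.

On the other hand, for $0\le t\le T$ the map $\psi_t$ takes $D\times Z_{-\eta}$ into $M^{-\ep}$. It takes $\partial D\times Z_\eta$ into $O$, because its speed is less than $1$. So $\psi_t\circ\iota$ is a homotopy of maps of pairs. By \eqref{push}, $\psi_T\circ\iota$ has image in $M^{-\ep}\cup O$. Thus $\iota^*=0$, which is a contradiction.
\end{proof}

\subsection{Applications to pinched metrics}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that the first statement fails for a sequence $(M_i,g_i)$ with $\ep_i\to0$. The diameters are bounded by Myers' theorem, and the injectivity radii are at least $\pi$ by Klingenberg's theorem. By Cheeger-Gromov compactness, a subsequence converges in $C^{1,\beta}$ to a simply connected manifold of constant curvature $1$. So there are diffeomorphisms $\varphi_i:S^4\to M_i$ with $\varphi_i^*g_i\to g_0$ uniformly. This contradicts Theorem \ref{thm2}.

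For the second statement, the induced metric is $g=e^{2u}(g_0+du\otimes du)$. Thus $\delta(g)\le C\ep^2$, and Theorem \ref{thm2} applies.
\end{proof}

For example, the theorem covers all ellipsoids in $\R^5$ with nearly equal axes. When the five axes are distinct, such an ellipsoid has only finitely many isometries.

\section{Appendix: Gauge-invariant functions}

Here we prove Lemma \ref{wilson}. It is a standard idea to separate gauge classes by averaged traces of holonomies (see for example \cite{T3}). We give the details because we need equivariance, and separation of tangent vectors which are only in $L^2$.

Regard $SU(2)$ as the unit sphere in the quaternions $\mathbb H$. For $x\ne-y$, let $P(x,y)$ be the parallel transport of $A$ from $y$ to $x$ along the shortest geodesic. Let $\Sigma=\{*\}\sqcup(S^4)^2\sqcup(S^4)^4$, where the point $*$ has unit mass. For $o\in S^4$, define $q_o:\Sigma\to\mathbb H$ almost everywhere by
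\begin{gather*}
q_o(*)=1,\qquad q_o(x,y)=P(o,x)P(x,y)P(y,o),\\
q_o(x,y,x',y')=q_o(x,y)\,q_o(x',y').
\end{gather*}
Set
\[ \Theta(A)(o,s,s')=\la q_o(s),q_o(s')\ra,\qquad\Theta:\cA\to\mathcal H=L^2(S^4\times\Sigma\times\Sigma). \]
A gauge transformation conjugates all the $q_o(s)$ by the same element, so $\Theta$ is gauge invariant. It is also $SO(5)$-equivariant.

Each value of $\Theta$ involves only a geodesic polygon $\ell$ of bounded length. The iterated integral expansion of parallel transport gives
\begin{equation}\label{dyson}
|d^r\Theta_A(a_1,\dots,a_r)|\le C^r\Big(\int_\ell|a_1|\Big)\prod_{j=2}^r\|a_j\|_{C^0}.
\end{equation}
By rotational invariance, the average of $\int_\ell\psi$ over the polygons is a constant multiple of $\int_{S^4}\psi$. So $d\Theta_A$ is bounded from $L^1$ to $L^1$ and from $L^2$ to $L^2$, and it depends continuously on $A\in C^0$.

\begin{lemma}\label{separate}
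Let $A$ and $A'$ be smooth and irreducible. If $\Theta(A)=\Theta(A')$, then $[A]=[A']$. If $a\in L^2$ satisfies $D_A^*a=0$ and $d\Theta_A(a)=0$, then $a=0$.
\end{lemma}

\begin{proof}
The quaternion $q_o(x,y)$ is the transport from $y$ to $x$ in the radial gauge centred at $o$. If these all commuted, $A$ would be reducible. So there is a non-empty open set of parameters giving non-commuting pairs $q_1,q_2$. For such a pair, $1,q_1,q_2,q_1q_2$ is a basis of $\mathbb H$. Hence the matrix $\int_\Sigma q_o\otimes q_o$ is invertible.

Suppose that $\Theta(A)=\Theta(A')$. For almost every $o$, the families $q_o$ and $q_o'$ have the same inner products. So $q_o'=Lq_o$ for an orthogonal map $L$ of $\mathbb H$ with $L1=1$. Since $L(q_1q_2)=L(q_1)L(q_2)$ for a non-commuting pair, $L$ preserves orientation, and so it is conjugation by a unit quaternion. Thus $A$ and $A'$ are gauge equivalent on $S^4\setminus\{-o\}$. The equivalence is parallel, so it extends over $-o$.

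Now suppose that $d\Theta_A(a)=0$, and use a dot for the derivative in the direction $a$. For almost every $o$,
\[ \la\dot q_o(s),q_o(s')\ra+\la q_o(s),\dot q_o(s')\ra=0\quad\text{for almost every }(s,s'). \]
Multiplying by $q_o(s')$ and integrating in $s'$ gives $\dot q_o=Lq_o$ for a linear map $L$. The same identity then shows that $L$ is skew, and $L1=0$. So $L=[\zeta,\cdot\,]$ for an imaginary quaternion $\zeta$. Put
\[ \xi(x)=P(x,o)\,\zeta\,P(o,x)-P(x,o)\dot P(o,x), \]
which is in $L^2$ for almost every $o$. The identity $\dot q_o(x,y)=[\zeta,q_o(x,y)]$ becomes
\[ \dot P(x,y)=\xi(x)P(x,y)-P(x,y)\xi(y)\quad\text{for almost every }(x,y). \]
In a parallel frame along the geodesic, this says that $\xi(x)-\xi(y)=-\int_y^xa$. So $\xi$ has covariant derivative $-a$ along almost every great circle. Integrating by parts along the geodesic flow on the unit tangent bundle gives $D_A\xi=-a$ in the sense of distributions. Then $\xi\in W^{1,2}$, and $D_A^*a=0$ implies $a=0$.
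\end{proof}

\begin{proof}[Proof of Lemma \ref{wilson}]
Let $W_n\subset\mathcal H$ consist of the functions which are polynomials of degree at most $n$ on each component of $S^4\times\Sigma\times\Sigma$. These subspaces are finite-dimensional and invariant, and their union is dense. Let $\Pi_n$ be the orthogonal projection onto $W_n$, and put $\Phi_n=n\,\Pi_n\Theta$. Polynomials are bounded, so \eqref{dyson} shows that $\Phi_n$ is analytic and satisfies (i). We show that (ii) and (iii) hold for all large $n$.

Suppose that (ii) fails for infinitely many $n$. Then there are $[A_n]\in K$ and $a_n\in\mathcal T_{A_n}$ with $\|a_n\|_{L^2}=1$ and
\[ d^2YM_{A_n}(a_n,a_n)+2n^2|\Pi_nd\Theta_{A_n}(a_n)|^2\le0. \]
By Lemma \ref{compact}, we may assume that $A_n\to A$ smoothly. By G\aa rding's inequality, the first term is at least $C^{-1}\|a_n\|_{W^{1,2}}^2-C$. So $a_n$ is bounded in $W^{1,2}$, and $|\Pi_nd\Theta_{A_n}(a_n)|\le C/n$. A subsequence converges in $L^2$ to some $a\ne0$ with $D_A^*a=0$ and $d\Theta_A(a)=0$. This contradicts Lemma \ref{separate}. So (ii) holds for all $n\ge n_0$.

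The local implicit function argument in the proof of Lemma \ref{reduction} uses only (i) and (ii). It shows that $\Phi_{n_0}$ is locally injective on $K$, because two nearby points of $K$ with the same image $y$ are both critical points of $G_{I,y}$. Now suppose that for infinitely many $n$ there are distinct $[A_n],[A_n']\in K$ with $\Phi_n(A_n)=\Phi_n(A_n')$. After passing to a subsequence, their limits have the same image under $\Theta$, so the limits coincide by Lemma \ref{separate}. Since $\Phi_{n_0}(A_n)=\Phi_{n_0}(A_n')$, this contradicts local injectivity. Hence (iii) holds for large $n$.
\end{proof}

\end{document}
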